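# Prandtl's expansion fails for a fixed smooth initial datum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth, compactly supported initial velocity, independent of the viscosity, for which the unforced three-dimensional Navier–Stokes equations with the no-slip condition have no Prandtl expansion in $L^\infty$ on any time interval $(0,T)$. Such data are generic in an open set of axisymmetric flows. The mechanism is a cross-flow instability of the boundary layer that the flow itself creates.

## 1. Introduction

On $\Omega=\{(x,z):x\in\mathbb R^2,\ z>0\}$ consider
$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0,\qquad u|_{z=0}=0,\qquad u|_{t=0}=u_0, \tag{1.1}$$
where $u_0$ is smooth, divergence free and tangent to the wall. Prandtl's theory predicts that, for some $T>0$, the solutions satisfy
$$u^\nu=u^E(t,x,z)+u^P(t,x,z/\sqrt\nu)+o(1)\quad\text{in }L^\infty((0,T)\times\Omega) \tag{1.2}$$
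as $\nu\to0$, where $u^E$ is the Euler solution. We show that this is false in general.

**Previous results.** Sammartino and Caflisch [17] justified the expansion for analytic data. Argenziano, Cannone and Sammartino [2] extended this to analytic data that slip along the wall. The expansion also holds when the vorticity vanishes or is analytic near the wall [15, 5, 11], for Gevrey perturbations of concave two-dimensional layers [6], and for plane-parallel flows [16].

In the negative direction, Grenier [8] obtained an instability of size $\nu^{1/4}$; see also [10]. Grenier and Nguyen [9] reached size one. They start from an analytic unstable layer $U(z/\sqrt\nu)$ placed in the initial datum, and add a perturbation and an external force of size $\nu^N$. Bian and Grenier [3] treat more general layers, again with a force. In all these results the datum or the force depends on $\nu$, so they do not decide (1.2) for a given smooth $u_0$.

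Liu, Ma, Wu and Zhang [14] recently proved a linear instability of prescribed three-dimensional layers. Their key idea is that a wave sees only the projection of the profile on its own direction. This projection can be increasing and convex at the wall, hence inviscidly unstable, even when the streamwise profile is concave. The physical mechanism goes back to [7]. We apply this idea to the nonlinear problem with a fixed datum.

**Results.** Call a Leray–Hopf solution *strong on $[0,t]$* if it lies in $L^\infty(0,t;L^6)$. We use the following classical facts [18, 19, 20]. A strong solution is the only Leray–Hopf solution with its datum, is smooth for positive times, and extends beyond $t$. At fixed $\nu$, data that are close in $L^2\cap L^6$ also have strong solutions on $[0,t]$, and these are close in $L^2$.

**Theorem 1.** *There exist a divergence-free $u_0\in C_c^\infty(\overline\Omega)$ tangent to the wall, a constant $c>0$, and sequences $t_j\to0$, $\nu_j=t_j^{3+o(1)}$, $\nu_j'=t_j^3$, such that $u^{\nu_j}$ and $u^{\nu_j'}$ are strong on $[0,t_j]$ and*
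$$\sup_{|x|<2,\ 0<Z<1}\Big|u^{\nu_j}\big(t_j,x,\sqrt{\nu_j}\,Z\big)-u^{\nu_j'}\big(t_j,x,\sqrt{\nu_j'}\,Z\big)\Big|\ge c. \tag{1.3}$$
*Consequently (1.2) fails for every $T>0$, every $u^E$ continuous on $[0,T)\times\overline\Omega$, and every function $u^P$.*

The last assertion holds because (1.2) would force the left side of (1.3) to tend to zero. It requires no solvability theory for Prandtl's equations.

Let $r=|x|$. Write axisymmetric fields as $b+ge_\theta$, with meridional part $b=b^re_r+b^ze_z$. Let $\mathcal D$ be the Fréchet space of smooth, axisymmetric, divergence-free fields $u_0=b_0+g_0e_\theta$ supported in $\{r\le2,\ z\le 2\}$ with $b_0|_{z=0}=0$. Put $V(r)=g_0(r,0)$. Let $p_0$ be the initial Euler pressure, that is, the decaying solution of
$$-\Delta p_0=\operatorname{div}(u_0\cdot\nabla u_0),\qquad \partial_zp_0|_{z=0}=0 .$$
For a compact interval $I\subset(0,2)$ and $v_0>0$, define the open set
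$$\mathcal O=\{u_0\in\mathcal D:\ |V|>v_0\text{ on }I,\ \text{ and }4r\,\partial_rp_0(r,0)-V^2\text{ takes both signs on }I\}.$$

**Theorem 2.** *The conclusion of Theorem 1 holds on a dense $G_\delta$ subset of $\mathcal O$. For suitable $I$ and $v_0$, the set $\mathcal O$ is nonempty.*

As in [2, 16], our data slip along the wall. We make no claim about data vanishing on the wall, about time intervals bounded away from zero, or about the inviscid limit in $L^2$.

**Outline.** The swirl forms a concave layer. Inside it, pressure and centrifugal force drive a radial flow of size $t$. Radial waves see only this cross-flow, which is increasing and convex at the wall, and they grow like $\exp(ct^{3/2}\nu^{-1/2})$. A seed of size $\nu^N$ thus becomes nonlinear at $t\approx\nu^{1/3}|\log\nu|^{2/3}$. The resulting vortices are weak, but they carry fluid across the layer and change the swirl by order one.

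Sections 2–4 prove this in a flat model. Sections 5–6 transfer it to (1.1), and Baire's theorem then gives a single datum. We use Grenier's method of high-order approximate solutions [8], a convergent amplitude series as in [9], complex sectors as in [17], and Ukai's formula [19].

Throughout, $\chi\in C_c^\infty(-1,1)$ satisfies $0\le\chi\le1$ and equals $1$ on $[-\frac12,\frac12]$.

## 2. The flat model and its spectrum

For parameters $\tau>0$ and $\mu\ge1$ set
$$\nu=\tau^3/\mu^2,\qquad \ell=\sqrt{\nu\tau}=\tau^2/\mu,\qquad t=\tau s,\qquad z=\ell\zeta .$$
Write $u=\tau b+ge_\theta$ and $v=b+ge_\theta$. For axisymmetric flows, (1.1) says that
$$\mathcal N(v):=\partial_sv-\ell^2\Delta v+\mathcal B(v,v)$$
is a gradient, where
$$\mathcal B(v,\tilde v)=\tau^2\,b\cdot\nabla\tilde v+\tau^2\,\frac{g\,\tilde b^r}{r}\,e_\theta-\frac{g\tilde g}{r}\,e_r. \tag{2.1}$$

Suppose $V(1)=1$ and $\partial_rp_0(1,0)=\frac14$, and put $y=(r-1)/\ell$. Freezing the coefficients at $r=1$ gives the *flat model* for $W=(u,\gamma,w)(s,y,\zeta)$:
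$$\partial_sW-\Delta W+B(W,W)+\nabla\pi=-\tfrac14e_1,\qquad \partial_yu+\partial_\zeta w=0,\qquad W|_{\zeta=0}=0. \tag{2.2}$$
Here $\nabla=(\partial_y,0,\partial_\zeta)$ and $B(W,\tilde W)=\mu(u\partial_y+w\partial_\zeta)\tilde W-\gamma\tilde\gamma e_1$. We identify $(e_1,e_2,e_3)$ with $(e_r,e_\theta,e_z)$.

Let $E(\xi)=\operatorname{erf}(\xi/2)$ and $\Theta=E(\zeta/\sqrt s)$. Let $U$ be the bounded solution of $\partial_sU-\partial_\zeta^2U=\Theta^2-\frac14$ with zero initial and boundary values. Then $\bar W=(U,\Theta,0)$ solves (2.2), and by scaling $U=sG(\zeta/\sqrt s)$.

**Lemma 3.** *$G$ is entire, and its derivatives have Gaussian decay in $|\arg\xi|\le\pi/6$. On $[0,\infty)$ we have $G'>0$, and $G''$ has exactly one zero $\xi_0$. This zero is simple, and $G''(0)>0$.*

*Proof.* We have $G-\frac\xi2G'-G''=E^2-\frac14$ and $G(0)=0$. Differentiating twice and using $E''=-\frac\xi2E'$ gives
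$$(G'''/E')'=\xi E-2E'.$$
This yields the decay of $G'''$. The decay of $G''$ and $G'$ follows because $G$ is bounded on $\mathbb R_+$. Duhamel's formula gives
$$G'(0)=\int_0^1\frac{\frac4\pi\sqrt{1-s}\,\arctan\sqrt{1-s}-\frac14}{\sqrt{\pi(1-s)}}\,ds=\frac2{\sqrt\pi}\Big(\frac34-\frac2\pi\Big)>0 .$$
Also $G''(0)=\frac14$ and $G'''(0)=\frac12G'(0)>0$.

The function $G'''/E'$ is strictly convex and tends to $+\infty$. Since $G''(\infty)=0$, the signs of $G'''$ must be $+,-,+$. Thus $G''$ rises, falls, and then rises to $0$, so it has a single simple zero. Finally, $G'$ rises from $G'(0)>0$ and then falls to $0$. ∎

For $\alpha>0$, the Rayleigh operator on $L^2(\mathbb R_+)$ is $R_\alpha\omega=G\omega-G''\psi$, where $\psi''-\alpha^2\psi=\omega$ and $\psi\in H^1_0$. Its essential spectrum is real. The theorem of [14] concerns small $\alpha$, and we need the whole unstable branch. The following index argument is in the spirit of [12, 13].

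**Lemma 4.** *There is $\alpha_*>0$ with the following property. For $\alpha<\alpha_*$, $R_\alpha$ has exactly one eigenvalue $c(\alpha)$ in $\operatorname{Im}c>0$, and it is algebraically simple. For $\alpha\ge\alpha_*$ it has none.*

*Proof.* Put $\tilde G=G-G(\xi_0)$ and $H=-G''/\tilde G>0$. Let $f''+Hf=0$, $f(0)=0$, $f'(0)=1$. Then $(f/\tilde G)'=\tilde G(0)/\tilde G^2$. So $f/\tilde G$ decreases from $0$ on $(0,\xi_0)$, and from $+\infty$ to $-\infty$ on $(\xi_0,\infty)$. Hence $f$ has one positive zero. By Sturm's theorem, the Dirichlet operator $-\partial^2-H$ has exactly one negative eigenvalue, which we call $-\alpha_*^2$.

Let $T=\sqrt H(\alpha^2-\partial^2)^{-1}\sqrt H$. By the Birman–Schwinger principle, the form $\langle(1-T)\cdot,\cdot\rangle$ is nonnegative for $\alpha\ge\alpha_*$. For $\alpha<\alpha_*$, the operator $1-T$ is invertible and has one negative eigenvalue.

In the unknown $\omega/\sqrt H$, the operator $R_\alpha-G(\xi_0)$ becomes $\tilde G(1-T)$, which is symmetric for this form. Root vectors for nonreal $c$ are $O(|G''|)$, so for them $\omega/\sqrt H\in L^2$. By symmetry, the form vanishes on the span of the root vectors with $\operatorname{Im}c>0$. This span meets $\ker(1-T)$ trivially. Its dimension is therefore $0$ if $\alpha\ge\alpha_*$, and at most $1$ otherwise.

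Let $\alpha<\alpha_*$. By Pontryagin's theorem [4, Ch. IX], a bounded operator that is symmetric for such a form has an eigenvector. Since $R_\alpha$ is real, it remains to exclude a real eigenvalue $c$.

The value $c=G(\xi_0)$ is excluded because $1-T$ is invertible. For other real $c$, take $\psi$ real. The equation $(G-c)\omega=G''\psi$ with $\omega\in L^2$ forces $\psi=0$ wherever $G=c$. On a maximal interval where, say, $\psi>0$, the function
$$\operatorname{sgn}(G-c)\,\big[(G-c)\psi'-G'\psi\big]$$
has derivative $\alpha^2|G-c|\psi>0$. But it is $\ge0$ at the left end and $\le0$ at the right end, finite or not. This is a contradiction. ∎

Set $\Lambda(\alpha)=\alpha\operatorname{Im}c(\alpha)$ for $0<\alpha<\alpha_*$, and $\Lambda=0$ otherwise. This function is continuous, by perturbation theory and Howard's bound $\operatorname{Im}c\le\sup|G|$. Fix $k\in(\alpha_*/2,\alpha_*)$ such that
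$$\int_k^{\alpha_*}\alpha^2\Lambda\,d\alpha\le\frac15\int_{\alpha_*/2}^k\alpha^2\Lambda\,d\alpha .$$
From now on $y\in\mathbb T=\mathbb R/(2\pi/k)\mathbb Z$. The inviscid growth rate of the harmonic $e^{inky}$, $n\ge0$, is
$$\lambda_n(s)=\sqrt s\,\Lambda(nk\sqrt s),\qquad\text{and}\qquad\int_s^1\lambda_n=\frac2{(nk)^3}\int_{nk\sqrt s}^{nk}\alpha^2\Lambda\,d\alpha\quad(n\ge1).$$
Note that $\lambda_1>0$ on $(0,1]$. For $n\ge2$ the integral vanishes if $k\sqrt s\ge\alpha_*/2$. Otherwise it is at most $\frac65n^{-3}\int_s^1\lambda_1$. Since $\frac65\sum_{n\ge2}n^{-3}<\frac14$, the function $\bar\lambda=\max_n\lambda_n$ satisfies
$$\int_s^1\bar\lambda\le\frac54\int_s^1\lambda_1\qquad(0\le s\le1). \tag{2.3}$$

## 3. Linear growth from time zero

In Sections 3 and 4, $\mu\to\infty$ and constants are independent of $\mu$.

Consider a harmonic $n\ge0$; negative harmonics follow by conjugation. With $\kappa=nk$, put
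$$A_+f=\kappa\int_0^\zeta e^{-\kappa(\zeta-\zeta')}f\,d\zeta',\qquad A_-f=\kappa\int_\zeta^\infty e^{-\kappa(\zeta'-\zeta)}f\,d\zeta'.$$
Following Ukai, set $q=u+iw$ and $Y=(q,\gamma)$. Incompressibility gives $w=-iA_+q$ and $u=q-A_+q$. In the no-slip Stokes problem $(\partial_s-\Delta)W+\nabla\pi=f$, taking the divergence gives $(\partial_\zeta+\kappa)\pi=f_3-A_-(f_3+if_1)$. The problem is thus equivalent to
$$(\partial_s-\partial_\zeta^2+\kappa^2)Y=\big(f_1-A_-(f_1-if_3),\ f_2\big),\qquad Y|_{\zeta=0}=0. \tag{3.1}$$

With primes denoting $\partial_\zeta$, the linearization of (2.2) at $\bar W$ becomes
$$\partial_sY=(\partial_\zeta^2-\kappa^2)Y+\mu L_n(s)Y+J_n(s)Y,\qquad L_n=-i\kappa U+K_n, \tag{3.2}$$
$$K_nY=\big(i(1-2A_-)U'A_+q,\ \ i\Theta'A_+q\big),\qquad J_nY=\big(2(1-A_-)\Theta\gamma,\ 0\big).$$
Let $S_n(s,s')$ be the propagator of (3.2), and $S_n^0$ the propagator without $K_n$ and $J_n$.

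For $s>0$, $K_n$ is compact on $L^2$ and $L_n$ is triangular. For $n\ge1$, the isomorphism $\partial_\zeta-\kappa:H^1\to L^2$ turns its first diagonal entry into $\omega\mapsto-i\kappa(U\omega-U''\psi)$. Hence $\max\operatorname{Re}\operatorname{spec}L_n(s)=\lambda_n(s)$. Moreover, the spectrum of $L_1(s)$ in the open right half-plane is one simple eigenvalue $\hat\lambda(s)$. Let $\Pi(s)$ be its spectral projection. The eigenvector has $\gamma\ne0$, because $(\hat\lambda+ikU)\gamma=i\Theta'A_+q$.

Put $\beta=k/2$. For $\vartheta\le\pi/8$, let $\mathcal X_\vartheta$ be the space of holomorphic functions on $|\arg\zeta|<\vartheta$ with norm $\|f\|_\vartheta=\sup e^{\beta|\zeta|}|f|$. By rotating contours, (3.2) can be solved in $\mathcal X_\vartheta$ ray by ray.

On $L^2$, and in the weighted sup norm on each ray, $\|A_\pm\|\le C$ and $\|\zeta^{-1}A_+\|\le Cn$. Since $|U'|\le C\sqrt s$ and $|\zeta\Theta'|\le C$, the two components of $K_n$ satisfy
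$$\|K_n^{(1)}\|\le C|s|^{1/2},\qquad\|K_n^{(2)}\|\le Cn,\qquad\text{and}\qquad\|J_n\|\le C. \tag{3.3}$$
The same bounds hold for derivatives with respect to the angle of the ray. They also hold on $L^2$ for complex $s$ with $|\operatorname{Im}s|\le\operatorname{Re}s\le1$.

**Lemma 5.** *Fix $n\ge1$ and $s_0,\varepsilon>0$. There is $C$ such that, for each $T>0$, all sufficiently large $\mu$ and all $s\in[s_0,1]$, we have on $L^2$*
$$\|S_n(s,s-T/\mu)\|\le Ce^{T(\lambda_n(s)+\varepsilon)},\qquad \|S_1(s,s-T/\mu)-e^{T\hat\lambda(s)}\Pi(s)\|\le Ce^{\varepsilon T}.$$

*Proof.* Both bounds hold for $e^{TL_n(s)}$, by Cauchy's formula and compactness in $s$. So it suffices to show that $\|S_n(s,s-T/\mu)-e^{TL_n(s)}\|\le3$ for large $\mu$. By compactness we may assume that $s$ converges as $\mu\to\infty$.

Rescale time by $\mu$. The contractions $S_n^0$ and their adjoints converge strongly to $e^{\mp it\kappa U(s)}$, as one checks on $C_c^\infty(0,\infty)$. Expand $S_n$ and $e^{TL_n}$ in Duhamel series about $S_n^0$ and $e^{-it\kappa U}$ respectively. The term $J_n$ contributes $O(1/\mu)$. Since $K_n$ is compact, every term containing it converges in norm. The two zeroth-order terms each have norm at most one. ∎

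**Lemma 6.** *For each $\varepsilon>0$ there are $C$ and $\vartheta_\varepsilon>0$ such that, for large $\mu$, all $n\ge0$ and $0\le s'\le s\le1$,*
$$\|S_n(s,s')\|\le C\exp\Big(\mu\int_{s'}^s\big(\lambda_n+\varepsilon(n+1)\big)\Big)$$
*on $L^2$ and on $\mathcal X_\vartheta$, $\vartheta\le\vartheta_\varepsilon$. The same holds for the $L^2$-adjoint $S_1^*$, and for $S_1^0$ with $\lambda_1$ replaced by $0$.*

*Proof.* First work on the real axis. The propagator $S_n^0$ is dominated pointwise by the heat semigroup. So its norm is at most $e^{\beta^2(s-s')}$, both on $L^2$ and in the weighted sup norm.

In the equivalent norm $\|q\|+\delta\|\gamma\|$, (3.3) gives $\|K_n\|\le C(\sqrt s+\delta n)$ and $\|J_n\|\le C/\delta$. Take $\delta$ small. Gronwall's inequality then proves the claim for $n=0$, for $n\ge n_0(\varepsilon)$, and for all $n$ on an interval $[0,s_0(\varepsilon)]$.

For the finitely many other $n$, on $[s_0,1]$, iterate Lemma 5 with $T$ large to get the $L^2$ bound. In this range $K_n$ is bounded from $L^2$ to the weighted sup norm, so Duhamel's formula gives the weighted bound too.

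Now consider the ray of angle $\varphi$ and a time interval of length at most $T/(\mu(n+1))$. By (3.3), the Duhamel series about the heat semigroup and its $\varphi$-derivative are bounded by a constant $C_T$, uniformly in $n$ and $\mu$. So for $|\varphi|\le1/C_T$ the propagator differs from the real one by at most $1$ in norm. Choose $T$ with $C+1\le e^{\varepsilon T}$, where $C$ is the real-axis constant, and iterate. This gives the claim with $2\varepsilon$.

The proofs for $S_1^0$ and $S_1^*$ are the same. For $S_1^*$, use the weight $\delta^{-1}$ and the bound $\|A_-\Theta'\|\le C$. ∎

Put
$$a(s)=\exp\Big(-\mu\int_s^1\lambda_1\Big).$$
The seed must be planted at $s=0$, where the layer has zero thickness and the spectral gap closes. We handle this with a complex-time variant of logarithmic convexity; compare [1].

**Lemma 7.** *There is a solution $Y(s)=S_1(s,0)Y_0$ with $\|Y(1)\|_{L^2}\ge c$ and the following properties.*

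1. *For each $\varepsilon>0$ there is $\vartheta>0$ such that $\|Y(s)\|_\vartheta\le e^{\varepsilon\mu}a(s)$ on $[0,1]$ for large $\mu$.*
2. *$Y_0$ is smooth and vanishes to infinite order at $\zeta=0$. For each $j$, $|\partial_\zeta^jY_0|\le e^{o(\mu)}a(0)e^{-\beta\zeta/2}$.*

*Proof.* Since $\mathcal X_{\pi/8}$ is dense in $L^2$, we can fix $\phi_1\in\mathcal X_{\pi/8}$ with $\Pi(1)^*\phi_1\ne0$. Let $\phi(s)=S_1(1,s)^*\phi_1$. We claim that, for each $s\in[0,1]$,
$$\log\|\phi(s)\|_{L^2}=\mu\int_s^1\lambda_1+o(\mu). \tag{3.4}$$
The upper bound is Lemma 6.

*Lower bound for $s>0$.* By Lemma 5, each backward step of length $T/\mu$ is a scalar of modulus $e^{T\lambda_1}$ times $\Pi^*+O(\delta)$, where $\delta\to0$ as $T\to\infty$. Consecutive projections differ by $o(1)$. Choose $C_0\ge1$ so that $\phi_1$ lies in the cone $\|(1-\Pi^*)\phi\|\le C_0\|\Pi^*\phi\|$. For small $\delta$, each step preserves this cone and multiplies $\|\Pi^*\phi\|$ by $e^{T\lambda_1}(1+O(\delta))$. Letting $\mu\to\infty$ and then $T\to\infty$ proves (3.4).

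*Lower bound for $s=0$.* The adjoint equation has the form $\partial_s\phi=(\mathsf A-\mathsf M(s))\phi$. Here $\mathsf A=k^2-\partial_\zeta^2$ is self-adjoint and positive, and by (3.3) $\mathsf M$ is holomorphic with $\|\mathsf M\|\le C\mu$. Picard iteration along segments issuing from $1$ extends $\phi$ holomorphically to $|\operatorname{Im}s|<\min(\operatorname{Re}s,1-\operatorname{Re}s)$.

There is no real zero of $\phi$ in this region: otherwise $\phi$ would vanish on an interval, hence identically. Put $\Phi(s,\varsigma)=\log\|\phi(s+i\varsigma)\|_{L^2}$. Since $i\mathsf A$ is skew-adjoint,
$$|\Phi_\varsigma|\le C\mu .$$
In particular $\Phi$ is finite and smooth. It is also subharmonic.

Let $\chi_1=\chi/\int\chi$. For $0<s<\frac12$ define
$$\bar\Phi(s)=\int\Phi(s,\xi s)\chi_1(\xi)\,d\xi,\qquad m(s)=\int(\Phi_s-\xi\Phi_\varsigma)(s,\xi s)\,\chi_1(\xi)\,d\xi .$$
Then $|\bar\Phi(s)-\Phi(s,0)|\le C\mu s$ and $|m-\bar\Phi'|\le C\mu$. Subharmonicity and an integration by parts give
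$$m'=\int(\Phi_{ss}-\xi^2\Phi_{\varsigma\varsigma})\chi_1\ge-\int(1+\xi^2)\Phi_{\varsigma\varsigma}\chi_1=\frac1s\int\Phi_\varsigma\,\big((1+\xi^2)\chi_1\big)'\ge-\frac{C\mu}s .$$

Fix $s_0<\frac14$. For large $\mu$, the first case gives $\Phi(2s_0,0)\le\Phi(s_0,0)$. So $m\le C\mu$ at some point of $[s_0,2s_0]$. Hence $\bar\Phi'(s)\le C\mu(1+\log(2s_0/s))$ on $(0,s_0]$. Integrating,
$$\log\|\phi(0)\|_{L^2}\ge\log\|\phi(s_0)\|_{L^2}-C\mu s_0,$$
with $C$ independent of $s_0$. Letting $\mu\to\infty$ and then $s_0\to0$ proves (3.4).

*The seed.* By Lemma 6 and (3.4), for each $\varepsilon$ there is $\vartheta$ with $\|\phi(0)\|_\vartheta\le e^{\varepsilon\mu}\|\phi(0)\|_{L^2}$. Also
$$\int|\phi(0)|^2(1-e^{-\delta/\zeta})\,d\zeta\le\sqrt\delta\,\big(\|\phi(0)\|_{L^\infty}^2+\|\phi(0)\|_{L^2}^2\big).$$
So for some $\delta=e^{-o(\mu)}$, the function $Y_0=e^{-\delta/\zeta}\phi(0)/\|\phi(0)\|_{L^2}^2$ satisfies
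$$\langle Y(1),\phi_1\rangle=\langle Y_0,\phi(0)\rangle\ge\tfrac12.$$
Property 1 follows from Lemma 6, and property 2 from Cauchy's estimates. ∎

## 4. Order-one instability in the flat model

By (2.3), we can fix $c_0>0$ so that $\tilde\lambda=\frac23\bar\lambda+c_0$ satisfies $\int_s^1\tilde\lambda\le\frac9{10}\int_s^1\lambda_1$ for all $s$.

Let $s_*$ maximize $\|Y(s)\|_{L^2}\exp(\mu\int_s^1\tilde\lambda)$ on $[0,1]$. This quantity is at most $e^{o(\mu)}a(s)^{1/10}$, and it is at least $c$ at $s=1$. Hence $s_*\to1$ and $\|Y(s_*)\|_{L^2}=e^{o(\mu)}$. Normalize $Y$ so that $\|Y(s_*)\|_{L^2}=1$; properties 1 and 2 persist.

From now on $0\le s\le s_*$, and
$$h(s)=\exp\Big(-\mu\int_s^{s_*}\tilde\lambda\Big),\qquad \|Y(s)\|_{L^2}\le h(s),\qquad a^{9/10}\le h\le1,\qquad\int_0^{s_*}h\le \frac C\mu. \tag{4.1}$$
For periodic fields, $\|W\|_\vartheta$ denotes the sum of the norms of the harmonics.

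**Proposition 8.** *There are absolute constants $\vartheta,\sigma_0,c_*,L,C>0$, with $C\sigma_0\le\frac12$, such that the following holds for large $\mu$. There are real fields $W_m$ with harmonics $|n|\le m$ and*
$$\|W_m(s)\|_\vartheta\le(Ch(s))^m .$$
*The field $W_1$ has harmonics $\pm1$ and corresponds to $Y$, and $W_m(0)=0$ for $m\ge2$. For $|\sigma|\le\sigma_0$, put $W^\sigma=\sum_m\sigma^mW_m$. Then $\bar W+W^\sigma$ solves (2.2), and*
$$\|\nabla W^\sigma(s)\|_{L^\infty}\le C\sqrt\mu\,h(s),\qquad \big|\{(y,\zeta):\ \zeta<L,\ |\gamma^{\sigma_0}(s_*)|>2c_*\}\big|\ge c_* . \tag{4.2}$$

*Proof.* **The first term.** Fix a small $\vartheta_0$. On $[0,\frac12]$, Lemma 7 and (4.1) give $\|Y\|_{\vartheta_0}\le h$.

For $s\in[\frac12,1]$, the operators $K_1(s)$ map the unit ball of $\mathcal X_{\vartheta_0}$ into a set of uniformly Lipschitz functions with uniform Gaussian decay. This set is precompact in $\mathcal X_{\vartheta_0}$. Restriction to $\mathbb R_+$ is injective and $K_1$ is bounded on $L^2$. The usual compactness argument therefore gives, for each $\varepsilon>0$,
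$$\|K_1(s)Y\|_{\vartheta_0}\le\varepsilon\|Y\|_{\vartheta_0}+C_\varepsilon\|Y\|_{L^2}.$$
Apply Duhamel's formula from $s=\frac12$, using $\|S_1^0(s,s')\|\le Ce^{c_0\mu(s-s')/2}$. The number $Q=\sup_s\|Y\|_{\vartheta_0}/h$ satisfies $Q\le C_\varepsilon+C(\varepsilon+\mu^{-1})Q$. Hence $\|W_1\|_{\vartheta_0}\le C_0h$.

**The series.** Let $W_m$ solve the linearized system with zero datum and source $-\sum_{i+j=m}B(W_i,W_j)$. We claim that, for a large constant $A$ and all $\vartheta<\vartheta_0$,
$$\|W_m(s)\|_\vartheta\le C_0\,m^{-3}(A/d)^{m-1}h(s)^m,\qquad d=\vartheta_0-\vartheta. \tag{4.3}$$
Write $w\partial_\zeta=(w/\zeta)\,\zeta\partial_\zeta$. Cauchy's estimate gives, for $\vartheta<\vartheta'<\vartheta_0$,
$$\|B(W_i,W_j)\|_\vartheta\le C\mu\|W_i\|_\vartheta\Big(j\|W_j\|_\vartheta+\frac{i\,\|W_j\|_{\vartheta'}}{\vartheta'-\vartheta}\Big).$$
Take $\vartheta'=\vartheta+d/(j+1)$. By induction, the source has norm at most
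$$C\mu C_0^2A^{m-2}d^{1-m}h^m\sum_{i+j=m}(ij)^{-2}\le C\mu C_0^2A^{m-2}d^{1-m}m^{-2}h^m .$$
Use Lemma 6 with $\varepsilon=c_0/4$. For $m\ge2$ and $n\le m$,
$$m\tilde\lambda-\lambda_n-\varepsilon(n+1)\ge mc_0/2 .$$
So Duhamel's integral gains a factor $C/(m\mu)$. This proves (4.3) if $A\ge CC_0$. Take $\vartheta=\vartheta_0/2$.

**The gradient.** In the variables (3.1), $W^\sigma$ solves a heat equation with source $O(\mu h)$. The gradient estimate for the heat kernel on $[\max(0,s-1/\mu),s]$ gives the first bound in (4.2). For $s\le1/\mu$ we also use property 2 of Lemma 7.

**The swirl.** By (4.1), $\|Y(s_*-T/\mu)\|_{L^2}\le e^{-c_0T}$. Lemma 5 then gives $\|(1-\Pi(s_*))Y(s_*)\|_{L^2}\le Ce^{-c_0T/2}$ for each $T$ and large $\mu$. So $Y(s_*)$ approaches the set of unit unstable eigenvectors of $L_1(1)$. These have $\gamma\ne0$.

For small $\sigma_0$ it follows that $\|\gamma^{\sigma_0}(s_*)\|_{L^2}\ge c\sigma_0-C\sigma_0^2\ge c\sigma_0/2$. Together with $|\gamma^{\sigma_0}|\le Ce^{-\beta\zeta}$, this gives the second bound in (4.2). ∎

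## 5. Approximate solutions in the half-space

Fix a datum $u_0$ as in $\mathcal D$, with any compact support, and a number $N$. Let $\eta\to0$, and set
$$\tau=\eta^3,\qquad\mu=N\log(1/\eta),\qquad\ell=\eta^6/\mu,\qquad X=(r-1)/\eta .$$
Thus $e^{o(\mu)}=\eta^{-o(1)}$. All residuals below are understood modulo gradients.

### 5.1 Function classes

We treat $y\in\mathbb T$ as an independent variable. In the equations, $\nabla_x$ then means $\nabla_x+\ell^{-1}e_r\partial_y$, and at the end we set $y=(r-1)/\ell$. Vector fields are axisymmetric and are measured through their Cartesian components. A field is *admissible* if it is divergence free and vanishes at $z=0$. Let $D=z\partial_z=\zeta\partial_\zeta$.

Let $\mathcal S$ be the class of families $f(s,x,z,y)$ such that, with $\partial_x$ taken at fixed $y$,
$$\sup_s\|(\eta\partial_x)^i\partial_y^jD^lf\|_{L^p(\Omega\times\mathbb T)}=O(\eta^{-\varepsilon})$$
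for all $i,j,l$, all $2\le p<\infty$ and all $\varepsilon>0$. By Hölder's inequality, $\mathcal S$ is an algebra.

Let $\mathcal S_0$ consist of its $y$-independent elements. Let $\mathcal W$ be the ideal of those $f$ that are supported in $|X|\le1$ and satisfy $\zeta^jf\in\mathcal S$ for all $j\ge0$. Since $p$ is arbitrary, $\mathcal W$ is unchanged if we use the measure $dX\,dy\,d\zeta$.

For an integer $M\ge3$, fixed in Lemma 10, define
$$\begin{aligned}
\mathcal C_1&=a\cdot\{f\in\mathcal W\text{ with harmonics }\pm1\},\\
\mathcal C_m&=h^m\cdot\{f\in\mathcal W\text{ with harmonics }|n|\le m\}\qquad(2\le m<M),\\
\mathcal C_M&=h^M\mathcal W,\qquad\mathcal F=\mathcal C_1+\dots+\mathcal C_M,\qquad \mathcal C=\mathcal F+\eta h^2\mathcal S_0 .
\end{aligned}$$
Then $\mathcal C_i\,\mathcal C_j\subset\mathcal C_{\min(i+j,M)}$ and $\mathcal S_0\,\mathcal C_m\subset\mathcal C_m$.

We always write the transport operator in (2.1) as
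$$\tau^2b\cdot\nabla=b_h\cdot\tau^2\nabla_x+\mu(b^z/\zeta)D,$$
where $b_h$ is the horizontal part of $b$. We use three facts.

**(F1)** On $\mathcal F$ we have $\tau^2\partial_r=\mu\partial_y+\eta^5\partial_X$. On $\mathcal S_0$, the operator $\tau^2\nabla_x$ gains $\eta^5$.

**(F2)** The average $f\mapsto\zeta^{-1}\int_0^\zeta f$ commutes with $D$, and it is bounded on $L^p$ by Hardy's inequality. Suppose that $f|_{\zeta=0}=0$ and that $f$ and $\partial_\zeta f$ lie in one of the classes above. Using the average for $\zeta\le1$, we see that $f/\zeta$ lies in the same class. This applies to $b^z$, since $\partial_\zeta b^z=-\ell\operatorname{div}_xb_h$. For admissible $b\in\mathcal S_0$, using the average for all $\zeta$ gives $\mu b^z/\zeta\in\eta^5\mathcal S_0$.

**(F3)** The splitting into swirl and meridional parts is given by horizontal Riesz transforms, so it preserves $\mathcal S_0$. The last two terms of (2.1) equal $ge_\theta\cdot\nabla(\tau^2\tilde b+\tilde ge_\theta)$. So on $\mathcal S_0$ the factor $1/r$ costs at most $\eta^{-1}$.

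In particular,
$$\mathcal B(v,\tilde v)\in\mathcal C\qquad\text{for admissible }v,\tilde v\in\mathcal C. \tag{5.1}$$

### 5.2 The laminar flow

This subsection is also valid for $\mu=1$ and $0\le s\le1$.

Put $b_1=g_0^2e_r/r-b_0\cdot\nabla b_0-\nabla p_0$. This field is smooth, divergence free and tangent to the wall, and $\nabla^jb_1=O(|(x,z)|^{-2-j})$. Let $\mathsf U(s,x,\zeta)$ be the bounded solution of
$$(\partial_s-\partial_\zeta^2)\mathsf U=V^2\Theta^2e_r/r-\nabla_xp_0(x,0)$$
with zero initial and boundary values. It equals $s$ times a combination of two fixed functions of $\zeta/\sqrt s$, with coefficients smooth in $x$. It tends to $sb_1(x,0)$ at a Gaussian rate as $\zeta\to\infty$. Set
$$\Psi=\ell\chi(z)\int_0^\zeta\big(\mathsf U-sb_1(x,0)\big)\,d\zeta',\qquad g^0=g_0-\chi(z)V(1-\Theta),$$
$$v^0=\tau^{-1}b_0+sb_1+(\partial_z\Psi,-\operatorname{div}_x\Psi)+g^0e_\theta .$$

Then $v^0$ is admissible, and its initial value corresponds to $u_0$. The field $v^0-\tau^{-1}b_0$ and its $x$-derivatives lie in $\mathcal S_0$, and so does $g^0/r$. Since $z(1-\Theta)=O(\ell)$, we have modulo $\tau\mathcal S_0$
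$$(\partial_s-\ell^2\Delta)v^0\equiv b_1+\chi V^2(\Theta^2-1)\frac{e_r}r,$$
$$\mathcal B(v^0,v^0)\equiv b_0\cdot\nabla b_0-\big(g_0^2+\chi V^2(\Theta^2-1)\big)\frac{e_r}r .$$
The right sides add up to $-\nabla p_0$. Therefore
$$\mathcal N(v^0)\in\tau\mathcal S_0,\qquad\text{and also}\qquad\tau^2|\nabla v^0|\le C\mu/\sqrt s. \tag{5.2}$$

Write $\mathcal N'(\bar v)$ for the linearization of $\mathcal N$ at $\bar v$.

**Lemma 9.** *(a) Let $\bar v\in v^0+\tau\mathcal S_0$ be admissible, and let $\varpi(s)>0$ be nondecreasing. For $f\in\varpi\mathcal S_0$ there is an admissible $v\in\varpi\mathcal S_0$ with $v(0)=0$ and $\mathcal N'(\bar v)v-f\in\eta\varpi\mathcal S_0$.*

*(b) For every $J$ there is an admissible $\bar v\in v^0+\tau\mathcal S_0$ with $\bar v(0)=v^0(0)$ and $\mathcal N(\bar v)\in\eta^J\mathcal S_0$.*

*Proof.* Consider the no-slip Stokes problem $(\partial_s-\ell^2\Delta)v+\nabla p=f$ with $v(0)=0$. The swirl part solves a Dirichlet heat equation. For the meridional part, define $A_\pm$ in the variable $z$ with $\kappa=|\nabla_x|$, and let $R=\nabla_x|\nabla_x|^{-1}$. As in (3.1),
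$$b^z=A_+Q,\qquad b_h=R(Q-b^z),\qquad(\partial_s-\ell^2\Delta)Q=-R\cdot f_h+A_-(f_3+R\cdot f_h),$$
with $Q=0$ on the wall.

The operators $A_\pm$ are restrictions of the Marcinkiewicz multipliers $|\xi|/(|\xi|\pm i\xi_3)$, so they are bounded on $L^p$. Their iterated commutators with $D$ are polynomials in $A_\pm$. Those of the Dirichlet heat semigroup have kernels with Gaussian bounds. All these operators commute with $\nabla_x$. Hence the Stokes solution operator preserves $\varpi\mathcal S_0$.

For (a), first solve the Stokes problem for $g$. Then solve it for $b$, adding the source $2g^0ge_r/r\in\varpi\mathcal S_0$. Since $\bar v\in\eta^{-3}\mathcal S_0$ and $\bar v-v^0\in\eta^3\mathcal S_0$, facts (F1)–(F3) show that every remaining term gains $\eta^2$.

For (b), start from (5.2) and apply (a) repeatedly with $\varpi=1$. A correction $v\in\eta^j\mathcal S_0$ with $j\ge3$ has $\mathcal B(v,v)\in\eta^{2j-1}\mathcal S_0$, so each step gains a factor $\eta$. ∎

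### 5.3 The wave packet

Assume now that $V(1)=1$ and $\partial_rp_0(1,0)=\frac14$. Since $h(0)\ge\eta^{CN}$, we can fix $\bar v$ as in Lemma 9(b) with $\mathcal N(\bar v)\in\eta\,\mathcal C$. Taylor expansion at $(r,z)=(1,0)$, together with $\tau^{-1}b_0=O(\tau\zeta)$, shows that
$$\text{multiplication by }\bar v-\bar W\text{ or by }D(\bar v-\bar W)\text{ maps }\mathcal F\text{ into }\eta\mathcal F. \tag{5.3}$$

Define the packet
$$P=W^{\sigma_0\chi(X)}.$$
By Lemma 7, Proposition 8 and Cauchy's estimates, $P\in\mathcal F$.

Call $W\in\mathcal F$ a *flat field with source $f\in\mathcal F$* if it solves the flat no-slip Stokes problem with source $f$, and $W(0)$ is either $0$ or $P(0)$. Here $X$ is a parameter. By (F2), $P$ is a flat field.

**Lemma 10.** *If $M$ is large enough, then for each $f\in\mathcal F$ there is a flat field $W$ with $W(0)=0$ and*
$$(\partial_s-\Delta_{y,\zeta})W+B(\bar W+P,W)+B(W,\bar W+P)+\nabla\pi=f .$$

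*Proof.* Let $f\in\mathcal C_m$, and let $\varpi$ be the corresponding weight, $a$ or $h^m$. If $m<M$, we solve the equation with $P$ omitted, and we will show that $W\in\mathcal C_m$. By (F2), the omitted terms then lie in $\mathcal C_{m+1}+\dots+\mathcal C_M$, so we can proceed by induction. If $m=M$, we solve the full equation.

In both cases we claim that the relevant propagator satisfies, uniformly in $X$,
$$\|S(s,s')\|_{L^2(dy\,d\zeta)}\le e^{o(\mu)}\varpi(s)/\varpi(s'). \tag{5.4}$$
For $m<M$ this is Lemma 6, applied to the finitely many harmonics allowed in $\mathcal C_m$.

For $m=M$, use the energy estimate for $\|(u,w)\|_{L^2}+\mu^{-1/2}\|\gamma\|_{L^2}$. By (4.2), the growth rate is at most $C_1\mu+C\mu^{3/2}h+C\sqrt{\mu/s}$. The last two terms have integral $O(\sqrt\mu)$. So (5.4) holds once $Mc_0\ge C_1$.

It remains to upgrade (5.4) to the norms defining $\mathcal W$. Write the transport terms in divergence form and use (3.1), noting that $A_-$ commutes with $\partial_\zeta$. The homogeneous equation becomes
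$$(\partial_s-\Delta)Y=\mu(\partial_yM_1+\partial_\zeta M_2)Y+M_0Y .$$
The $M_i$ are composed of $A_\pm$, the Hilbert transform in $y$, and multiplications by components of $\bar W$ and $P$. They and their iterated commutators with $\partial_X,\partial_y,D,\zeta$ are bounded on $L^p(dy\,d\zeta)$. The operator $e^{t\Delta}\nabla$ and its commutators have norm $O(t^{-1/2})$.

Hence the Duhamel series converges on time steps of length at most $\mu^{-3}$. On such a step, the propagator and its commutators are bounded on $L^p$. A full step also maps $L^2$ to $L^p$ with norm $O(\mu^{3/2})$. Using the last step for smoothing, we obtain (5.4) on $L^2\cap L^p$.

Finally, $S(s,s')$ is a product of at most $\mu^3+1$ steps. By Leibniz's rule, its $j$-fold commutator is a sum of $O(\mu^{3j})$ products. Each product consists of at most $j$ commuted steps and at most $j+1$ propagators. So the commutators also obey (5.4) on $L^2\cap L^p$. Duhamel's formula gives $W\in\mathcal C_m$. ∎

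For a flat field $W$ put $\psi=\int_0^\zeta u\,d\zeta'$, so that $w=-\partial_y\psi$. With $\chi=\chi(z)$, define
$$\mathcal TW=\frac{\chi u+\ell\chi'\psi}r\,e_r+\chi\gamma\,e_\theta+\frac\chi r\Big(w-\frac\ell\eta\,\partial_X\psi\Big)e_z .$$
This field is admissible, since its meridional part has Stokes stream function $\ell\chi\psi$.

**Lemma 11.** *Let $W,\tilde W$ be flat fields, and let $f$ be the source of $W$. Modulo $\eta\,\mathcal C$ we have $\mathcal TW\equiv W$ and*
$$(\partial_s-\ell^2\Delta)\mathcal TW\equiv f,\qquad\mathcal B(\mathcal TW,\mathcal T\tilde W)\equiv B(W,\tilde W),$$
$$\mathcal B(\bar v,\mathcal TW)\equiv B(\bar W,W),\qquad\mathcal B(\mathcal TW,\bar v)\equiv B(W,\bar W).$$

*Proof.* The nonzero harmonics of $\psi$ lie in $\mathcal F$, because $\partial_y\psi=-w$. The zero harmonic, cut off in $z$, lies in $h^2\mathcal S_0$, because $\mathcal C_1$ contains no zero harmonic. Since $r=1+\eta X$ and $\ell/\eta\le\eta^5$,
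$$\mathcal TW-W\in\eta\mathcal F+\eta^5h^2\mathcal S_0 .$$
By (F2), the same holds for $((\mathcal TW)^z-w)/\zeta$. The three bilinear relations now follow term by term from (F1), (F2), (5.3) and $\bar v\in\eta^{-3}\mathcal S_0$.

Let $\mathcal H=\partial_s-\Delta_{y,\zeta}$. By (3.1), $\mathcal Hq$ and $\mathcal H\gamma$ lie in $\mathcal F$. The gradient estimate for the heat kernel, with property 2 of Lemma 7, bounds the trace $\partial_\zeta q|_{\zeta=0}$ and its $X,y$-derivatives with the same weights. For each harmonic,
$$\mathcal HA_+q=A_+\mathcal Hq-\kappa e^{-\kappa\zeta}\,\partial_\zeta q|_{\zeta=0}.$$
So $\mathcal HW\in\mathcal F$. Hence $\nabla\pi\in\mathcal F$, and $\pi=-\int_\zeta^\infty\partial_\zeta\pi\in\mathcal F$. Moreover,
$$\mathcal H\psi=\int_0^\zeta\mathcal Hu\,d\zeta'-\partial_\zeta u|_{\zeta=0}$$
has the same structure as $\psi$.

On $|X|\le1$, the operator $\ell^2\Delta-\Delta_{y,\zeta}$ is $\ell/\eta$ times a differential operator in $X,y$ with uniformly smooth coefficients. Commutators with the cutoffs in $z$ carry a factor $\ell^2$, since $\partial_\zeta=\ell z^{-1}D$ on the support of $\chi'$. Taking $\ell\chi\pi$ as the pressure gives the linear relation. ∎

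**Proposition 12.** *For every $J$ there is an admissible field*
$$v^a=v^0+P+\mathsf e,\qquad \mathsf e\in\eta\mathcal W+\eta^2\mathcal S_0,$$
*with $v^a(0)=v^0(0)+\mathcal TP(0)$ and $\mathcal N(v^a)\in\eta^J\mathcal S$.*

*Proof.* Put $v^1=\bar v+\mathcal TP$. Since $\bar W+P$ solves (2.2), Lemma 11 gives $\mathcal N(v^1)\in\eta\,\mathcal C$.

For every $f\in\mathcal C$ there is an admissible $v\in\mathcal C$ with $v(0)=0$ and $\mathcal N'(v^1)v-f\in\eta\,\mathcal C$. For the part of $f$ in $\mathcal F$, take $v=\mathcal TW$ with $W$ from Lemma 10, and apply Lemma 11. For the part in $\eta h^2\mathcal S_0$, use Lemma 9(a). The resulting field lies in $\eta h^2\mathcal S_0$, so its interaction with $\mathcal TP$ lies in $\eta\,\mathcal C$.

Suppose $v^j\in v^1+\eta\,\mathcal C$ and $\mathcal N(v^j)=\eta^jf$ with $f\in\mathcal C$. Set $v^{j+1}=v^j-\eta^jv$, with $v$ as above. By (5.1), $\mathcal N(v^{j+1})\in\eta^{j+1}\mathcal C$. Take $v^a=v^J$. ∎

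## 6. Exact solutions and proof of the theorems

Now set $y=(r-1)/\ell$. By Sobolev's inequality in $y$, elements of $\mathcal S$ then have $L^p(\Omega)$ norms at most $\eta^{-o(1)}$. The next lemma applies to the field of Proposition 12. It also applies with $\mu=1$, $s_*=1$, $P=0$ and $v^a=\bar v$ from Lemma 9(b).

**Lemma 13.** *If $J$ is large and then $\eta$ is small, the solution $v$ with datum $v^a(0)$ is strong on $[0,s_*]$, and $\|v-v^a\|_{H^1}\le\ell^3$ there.*

*Proof.* The equation for $\rho=v-v^a$, with $\rho(0)=0$, has a local axisymmetric solution in $C_sH^1_0\cap L^2_sH^2$. We estimate it as long as $\|\rho\|_{H^1}\le\ell^3$. Unmarked norms are $L^2$ norms, and $F$ is the residual of $v^a$. With $\rho_b$ the meridional part of $\rho$,
$$\frac12\frac d{ds}\|\rho\|^2+\ell^2\|\nabla\rho\|^2\le\tau^2\Big|\int(\rho_b\cdot\nabla v^a)\cdot\rho\Big|+C\int\frac{|g^a|+\tau^2|b^{a}_h|+|\rho_h|}r\,|\rho|^2+\|F\|\|\rho\| .$$
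Recall that $|f_h|/r\le|\nabla_xf|$ for every axisymmetric field $f$.

By (4.2) and (5.2), the contribution of $v^0+P$ is at most $C(\mu s^{-1/2}+\mu^{3/2}h)\|\rho\|^2$. The time integral of this coefficient is $O(\mu)$.

For $\mathsf e$, integrate by parts in the first term. We have
$$\|\mathsf e\|_{L^{36}}+\|\mathsf e_h/r\|_{L^{36}}\le\eta^{1-o(1)},\qquad\|\rho\|_{L^{36/17}}\le C\ell^{-1/12}(\|\rho\|+\ell\|\nabla\rho\|).$$
Since $\tau^2=\mu\ell$, the contribution of $\mathsf e$ is at most $\eta^{1/2-o(1)}(\|\rho\|+\ell\|\nabla\rho\|)^2$.

The cubic term is at most $C\|\rho\|_{H^1}\|\nabla\rho\|^2$ and is absorbed by the viscosity. Gronwall's inequality gives
$$\sup_s\|\rho\|^2+\ell^2\int\|\nabla\rho\|^2\,ds\le e^{C\mu}\eta^{2J-1}, \tag{6.1}$$
with $C$ independent of $J$.

The $L^6$ norms of $v^a$, $\nabla_xv^a$ and $Dv^a$ are at most $\eta^{-C}$. By Hardy's inequality, the terms containing $\mathcal B$ in the equation for $\rho$ have $L^2$ norm at most $\eta^{-C}\|\rho\|_{W^{1,3}}$. Test the equation with the Stokes operator applied to $\rho$, and use $\|\nabla\rho\|_{L^3}^2\le C\|\nabla\rho\|\|\nabla^2\rho\|$. This gives
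$$\frac d{ds}\|\nabla\rho\|^2\le\eta^{-C}\big(\|\rho\|_{H^1}^2+\|F\|^2\big),$$
again with $C$ independent of $J$. Integrate and insert (6.1). Since $e^{C\mu}$ is at most a fixed power of $1/\eta$, we get $\|\rho\|_{H^1}\le\ell^3/2$ for large $J$. So $\rho$ extends to $[0,s_*]$.

The resulting $v$ lies in $L^\infty_sL^6$. It solves a Stokes problem with datum in $L^2$ and force in $L^2_sL^2$. The corresponding $u$ is therefore a strong solution of (1.1). ∎

For a solution of (1.1) that is strong on $[0,t]$, let $\mathcal E(u_0,\nu,t,c)$ be the set
$$\Big\{(x,z):\ r<2,\ \ z<L\sqrt{\nu t},\ \ \big|u^\nu(t,x,z)\cdot e_\theta-V(r)E(z/\sqrt{\nu t})\big|>c\Big\}.$$

**Proposition 14.** *Let $u_0\in\mathcal D$.*

*(a) For each $c>0$ and all small $t$, the solution with $\nu=t^3$ is strong on $[0,t]$, and $|\mathcal E(u_0,t^3,t,c)|<t^3$.*

*(b) Suppose that $4r_0\,\partial_rp_0(r_0,0)=V(r_0)^2\ne0$ for some $r_0\in(0,2)$, and let $j\ge1$. Every neighbourhood of $u_0$ in $\mathcal D$ contains a datum $\tilde u_0$ with the following property. For some $t<1/j$ and $\nu\in(t^{3+1/j},t^3)$, its solution is strong on $[0,t]$ and*
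$$|\mathcal E(\tilde u_0,\nu,t,c_*|V(r_0)|)|>t^3 .$$

*Proof.* In the setting of Lemma 13, on $\zeta<2L$, the swirl equals
$$V\Theta+P\cdot e_\theta+O(\ell)+(\mathsf e+\rho)\cdot e_\theta .$$
By Chebyshev's inequality, $|\mathsf e|+|\rho|$ exceeds any fixed positive number only on a set of measure $o(\tau^3)$. Taking $\mu=1$, $P=0$ and $\tau=t$ proves (a).

For (b), rescale lengths by $r_0$ and velocities by $|V(r_0)|$, and reflect if necessary. Then $V(1)=1$ and $\partial_rp_0(1,0)=\frac14$. Let $\tilde u_0$ be the datum corresponding to $v^0(0)+\mathcal TP(0)$.

The difference $\tilde u_0-u_0$ is smooth, axisymmetric and divergence free. It vanishes on the wall and is supported in $\{|r-1|\le\eta,\ z\le1\}$. By property 2 of Lemma 7,
$$\|\tilde u_0-u_0\|_{C^i}\le\ell^{-i}e^{o(\mu)}a(0)=\eta^{N\int_0^1\lambda_1-6i-o(1)} .$$
So, in the original units, $\tilde u_0$ lies in the given neighbourhood if $N$ is large and then $\eta$ is small.

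Take $t=\tau s_*$. Since $s_*\to1$, we may assume, after doubling $L$ once and for all, that the set in (4.2) lies in $\zeta<L\sqrt{s_*}$. The interval $|r-1|\le\eta/2$ contains at least $c\eta/\ell$ periods in $y$. So $|P\cdot e_\theta|>2c_*$ on a subset of $\{z<L\sqrt{\nu t}\}$ of volume at least
$$c\eta\ell=c\eta^7/\mu\gg\eta^9=\tau^3 .$$
Finally, $\nu/t^3$ is comparable to $\mu^{-2}$, which tends to zero logarithmically in $t$. Undoing the scaling changes only constants. ∎

**Proof of Theorem 2.** Put $c=c_*v_0$. Let $\mathcal G_j$ be the set of $u_0\in\mathcal O$ for which there are $t<1/j$ and $\nu\in(t^{3+1/j},t^3)$ such that the solution is strong on $[0,t]$ and $|\mathcal E(u_0,\nu,t,c)|>t^3$.

The set $\mathcal G_j$ is open. Indeed, strong solutions are stable at fixed $\nu$, and the measure of a strict superlevel set is lower semicontinuous under $L^2$ convergence. It is dense in $\mathcal O$ by Proposition 14(b), since the intermediate value theorem provides $r_0\in I$. By Baire's theorem, $\bigcap_j\mathcal G_j$ is a dense $G_\delta$ subset of $\mathcal O$.

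Take $u_0$ in this set, with corresponding $t_j$ and $\nu_j$, and put $\nu_j'=t_j^3>\nu_j$. Pass to the variables $(x,Z)$, where $Z=z/\sqrt\nu$. Both solutions are then compared with the same function $V(r)E(Z/\sqrt{t_j})$ on the same region $\{r<2,\ Z<L\sqrt{t_j}\}$.

For $\nu_j$, the deviation exceeds $c$ on a set of measure greater than $t_j^3/\sqrt{\nu_j}$. For $\nu_j'$ and large $j$, Proposition 14(a) shows that it exceeds $c/2$ only on a set of measure less than $t_j^3/\sqrt{\nu_j'}$. So some point lies in the first set and not in the second. This proves (1.3), with constant $c/2$, for all large $j$.

It remains to exhibit an element of $\mathcal O$. Let $\phi\in C_c^\infty(\mathbb R^3)$ be an axisymmetric pure swirl with $\|\phi\|_{L^2}=1$, and put $\phi_\varepsilon=\varepsilon^{-3/2}\phi((\cdot-e_z)/\varepsilon)$. As $\varepsilon\to0$, the tensor $\phi_\varepsilon\otimes\phi_\varepsilon$ tends to $\frac12\operatorname{diag}(1,1,0)\,\delta_{e_z}$. So the wall pressure $p_\varepsilon$ of $\phi_\varepsilon$ converges in $C^1$ to
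$$\frac1{4\pi}\Delta_x(1+r^2)^{-1/2}=\frac{r^2-2}{4\pi(1+r^2)^{5/2}},$$
whose derivative is positive on $(0,2)$.

Fix $\varepsilon$ so small that $\partial_rp_\varepsilon>0$ on $I=[\frac12,1]$. Choose $V\in C_c^\infty(0,2)$, positive on $I$, such that $4r\,\partial_rp_\varepsilon-V^2$ takes both signs on $I$. Set
$$u_0=\phi_\varepsilon+V(r)\chi(z/\delta)e_\theta .$$
For small $\delta$ the two terms have disjoint supports. The second adds to $\Delta p_0$ a uniformly bounded function supported in a set of volume $O(\delta)$. It therefore changes $\nabla p_0$ by $o(1)$ uniformly. Thus $u_0\in\mathcal O$ for small $\delta$ and $v_0<\min_IV$. This proves Theorem 2, and Theorem 1 follows. ∎
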